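\documentclass[11pt]{amsart}
\usepackage{amsmath, amsthm, amsfonts, amssymb}
\usepackage[mathscr]{eucal}
\def\bR{{\mathbb R}}
\def\bZ{{\mathbb Z}}
\def\bQ{{\mathbb Q}}
\def\bC{{\mathbb C}}
\def\bF{{\mathbb F}}
\def\bH{{\mathbb H}}
\def\cI{{\mathscr I}}
\def\sA{{\mathsf A}}
\def\sB{{\mathsf B}}
\def\sC{{\mathsf C}}
\def\sD{{\mathsf D}}
\def\odd{{\rm I}}
\def\even{{\rm II}}
\def\ni{\noindent}
\newcommand{\heading}[1]{\vskip6mm\begin{center}{\bf #1}\end{center}\vskip3mm}
\newcommand{\no}[1]{\vskip2mm\noindent{\bf #1.}}
\newtheorem{theo}{Theorem}
\newtheorem{lemm}{Lemma}
\newtheorem{prop}{Proposition}

\begin{document}

\title[Intersection forms of hyperbolic four-manifolds]
{Intersection forms of closed hyperbolic four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\heading{1. Introduction}

Let $X$ be a closed connected oriented four-manifold. Intersection of cycles defines a unimodular symmetric bilinear form on $H_2(X,\bZ)$ modulo torsion, the {\it intersection form} of $X$. If $X$ is hyperbolic, its Pontryagin form vanishes ([Ch]), so its signature is zero. By the classification of indefinite unimodular forms ([Se], Ch.\,V), the intersection form is then one of
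$$\even_{r,r}=\begin{pmatrix}0&1\\1&0\end{pmatrix}^{\oplus r},\qquad
\odd_{r,r}=\begin{pmatrix}1&0\\0&-1\end{pmatrix}^{\oplus r},$$
according as it is even or odd. This paper is concerned with the problem of deciding which of these forms occur.

\vskip1mm

Few intersection forms of closed hyperbolic manifolds have been computed. Ratcliffe and Tschantz [RT] showed that the form of the Davis manifold [D] is $\even_{36,36}$. Ma and Zheng [MZ] classified the $56$ orientable small covers of the right-angled $120$-cell, and found all their forms to be even. Martelli asked in [M] whether an odd form can occur. This was answered by Martelli, Riolo and Slavich [MRS1], who constructed a closed hyperbolic four-manifold containing a surface of self-intersection $1$; in [MRS2] they embedded more general plumbings in such manifolds. Their constructions prescribe a sublattice of the intersection form, but not its rank.

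\vskip1mm

We shall solve the problem up to finitely many forms. Our main result (Theorem 2) implies that {\it every unimodular symmetric bilinear form of signature zero and of rank at least $2718$ is the intersection form of a closed oriented arithmetic hyperbolic four-manifold}. Thus, in large rank, the signature is the only obstruction. The construction also yields many forms of smaller rank, but not all of them, and we leave the remaining ones undecided. Among them is the form of rank zero, which could only belong to a hyperbolic rational homology sphere.

\vskip1mm

Poincar\'e duality gives
\begin{equation}
r=\tfrac12\chi(X)-1+b_1(X).
\end{equation}
The manifolds of Theorem 2 are assembled from right-angled $120$-cells. The orbifold Euler characteristic of this polytope is $17/2$, and the numerator $17$ divides the Euler characteristic of every such manifold. So to reach all large $r$ we have to vary $b_1$, and to know it exactly. For this purpose we construct in \S4 two manifolds with $b_1=0$, using the description of the $120$-cell by the Hopf fibration given in \S3. The first is a small cover, and so is one of the manifolds of [MZ]. The second is {\it a closed hyperbolic four-manifold with Betti numbers $1,0,270,0,1$ and intersection form $\odd_{135,135}$}. The proof that its form is odd rests on averaging over a symmetry of order five, and is independent of [MRS1]. In \S5 we cut these two manifolds along totally geodesic hypersurfaces and glue the pieces according to a graph. Gluing of this kind is a well-known device; see Gromov and Piatetski-Shapiro [GP], and Lubotzky [L]. What makes it effective here is that $b_1$ is still zero after cutting.

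\vskip1mm

In \S6 we remove the divisibility by $17$ with the help of the Davis manifold. We prove there that {\it for some constant $c$, whenever $b\geqslant c$ and $r\geqslant 18b+c$, both $\even_{r,r}$ and $\odd_{r,r}$ are realized by closed hyperbolic four-manifolds with first Betti number $b$}.

\heading{2. Preliminaries}

\no{2.1} Let $P\subset\bH^4$ be the regular right-angled $120$-cell. Its orbifold Euler characteristic is
$$1-\frac{120}2+\frac{720}4-\frac{1200}8+\frac{600}{16}=\frac{17}2 .$$
We identify the set $V$ of facets of $P$ with the set of vertices of the dual $600$-cell, that is, with the binary icosahedral group of unit quaternions. For distinct $x,y\in V$ we have
\begin{equation}
{\rm Re}(x^{-1}y)\leqslant\cos(\pi/5),
\end{equation}
with equality exactly when the two facets meet. In that case we call $x$ and $y$ {\it adjacent}, or {\it neighbours}. This makes $V$ into a graph, and subsets of $V$ will be regarded as induced subgraphs. Left and right translations are automorphisms of this graph.

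The reflections $s_x$ in the facets generate a lattice $W$, with defining relations $s_x^2=1$, and $s_xs_y=s_ys_x$ for adjacent $x,y$. It has finite index in the Coxeter simplex group $[4,3,3,5]$, which is arithmetic. Every element of finite order of $W$ is conjugate to a product of reflections in pairwise adjacent facets.

\no{2.2} We recall a construction which goes back to Vesnin [V] and to Davis and Januszkiewicz [DJ]. Let $\Lambda$ be a finite $\bF_2$-vector space with a linear form $\varepsilon$. By a {\it colouring} we shall mean a map $\lambda:V\to\Lambda$ whose image spans $\Lambda$, which takes linearly independent values on every set of pairwise adjacent facets, and which satisfies $\varepsilon(\lambda(x))=1$ for all $x$.

Take copies $P\times\{\alpha\}$ of $P$, for $\alpha\in\Lambda$. For every $x\in V$, glue $P\times\{\alpha\}$ to $P\times\{\alpha+\lambda(x)\}$ by the identity of the facet $x$. We get a closed connected hyperbolic manifold $M(\lambda)$, the quotient of $\bH^4$ by the kernel of the homomorphism $W\to\Lambda$, $s_x\mapsto\lambda(x)$. We orient it by giving $P\times\{\alpha\}$ the sign $(-1)^{\varepsilon(\alpha)}$. If $\dim\Lambda=4$, it is called a {\it small cover}; in that case the ring $H^*(M(\lambda),\bF_2)$ is generated by its elements of degree one ([DJ], Theorem 4.14).

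Let $T\subset V$ be a set of pairwise non-adjacent facets such that $\lambda(V\setminus T)$ spans $\Lambda$. If we omit the gluings along the facets in $T$, we get a compact connected aspherical manifold $Y(\lambda,T)$ with totally geodesic boundary. Its fundamental group is the kernel of $W^T\to\Lambda$, where $W^T$ is generated by the $s_x$ with $x\notin T$. The boundary components lying over $t\in T$ correspond to the cosets in $\Lambda$ of the subspace spanned by the colours of the neighbours of $t$. Translation by $\lambda(t)$ induces a fixed-point free isometric involution $\tau_t$ of the union of these components, and the identifications by the $\tau_t$ give back $M(\lambda)$.

\vskip1mm

The following lemma is a special case of the known description of the rational cohomology of such spaces (see [CP]).

\begin{lemm}
Assume that for every nonzero linear form $\omega$ on $\Lambda$, the graph
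$U_\omega=\{x\in V\setminus T\ |\ \omega(\lambda(x))=1\}$
is connected. Then $b_1(Y(\lambda,T))=0$.
\end{lemm}

\begin{proof}
By Shapiro's lemma, $H^1(Y(\lambda,T),\bQ)$ is the direct sum, over all linear forms $\omega$, of the spaces $H^1(W^T,\bQ_\omega)$, where $s_x$ acts on $\bQ_\omega=\bQ$ by $(-1)^{\omega(\lambda(x))}$. Let $f$ be a $1$-cocycle with values in $\bQ_\omega$. If $\omega(\lambda(x))=0$, the relation $s_x^2=1$ gives $f(s_x)=0$. If $x,y\in U_\omega$ are adjacent, the relation $s_xs_y=s_ys_x$ gives $f(s_x)=f(s_y)$. So $f(s_x)$ is constant on $U_\omega$ and zero elsewhere, which means that $f$ is a coboundary.
\end{proof}

\begin{lemm}
Let $Y_1,\ldots,Y_k$ be compact connected manifolds with $b_1=0$. Let $X$ be obtained from them by gluing some pairs of boundary components, and by identifying some of the other boundary components with themselves through fixed-point free involutions. Let $G$ be the graph with a vertex for each $Y_i$ and an edge for each glued pair. Then $H_1(X,\bQ)\cong H_1(G,\bQ)$.
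\end{lemm}

\begin{proof}
Identifying a component $N$ with itself by $\tau$ amounts to attaching the mapping cylinder of the double covering $N\to N/\tau$. This covering is surjective on rational homology, so the $Y_i$ still have $b_1=0$ after these identifications. The assertion now follows from the Mayer--Vietoris sequence of a graph of connected spaces.
\end{proof}

\no{2.3} In the Clifford algebra of $\bR^{4,1}$, let $n_x$ be a unit normal vector to the facet $x$. Since $P$ is right-angled,
\begin{equation}
n_xn_y=-n_yn_x\quad\mbox{if $x$ and $y$ are adjacent}.
\end{equation}
The $n_x$ and $-1$ generate a central extension $\widetilde W$ of $W$ by $\{\pm1\}$. For a subgroup $\Gamma$ of $W$, let $\widetilde\Gamma$ be its inverse image in $\widetilde W$. If $\Gamma$ is torsion-free and preserves orientation, then $\widetilde\Gamma$ is its inverse image in ${\rm Spin}(4,1)$, and the class of this extension in $H^2(\Gamma,\bF_2)$ is the Stiefel--Whitney class $w_2$ of $\bH^4/\Gamma$.

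We shall use Wu's formula: if $X$ is a closed oriented four-manifold, then $\xi^2=w_2(X)\,\xi$ for all $\xi\in H^2(X,\bF_2)$. In particular, $z\cdot z\equiv\langle w_2(X),z\rangle$ (mod $2$) for $z\in H_2(X,\bZ)$.

\heading{3. The $120$-cell and the Hopf fibration}

\no{3.1} After a conjugation, we may assume that $V$ contains the complex number $\eta=e^{i\pi/5}$. The Hopf map $h(x)=xix^{-1}$ takes $V$ onto the set of vertices of a regular icosahedron $\cI$, and the left translations of $V$ induce the rotations of $\cI$. The {\it fibres} of $h$ are the twelve cosets $x\langle\eta\rangle$. Each is a cycle of length ten in the graph $V$, the neighbours of $x$ in its own fibre being $x\eta^{\pm1}$. (This decomposition into decagons is classical; see [Co].) Each fibre is the union of two cosets of the group $Z=\langle\eta^2\rangle$ of order five. These cosets will be called {\it half-fibres}.

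For $x,y\in V$, let $\langle x,y\rangle$ be the orthogonal projection of the quaternion $x^{-1}y$ to $\bC$. It is invariant under left translations, and
$$\langle y,x\rangle=\overline{\langle x,y\rangle},\qquad
\langle x\eta^m,y\eta^n\rangle=\eta^{n-m}\langle x,y\rangle,\qquad
|\langle x,y\rangle|^2=\tfrac12(1+\cos\theta),$$
where $\theta$ is the angle between $h(x)$ and $h(y)$.

\begin{lemm}
Let $x\in V$, and let $u\neq h(x)$ be a vertex of $\cI$. If $u$ is not adjacent to $h(x)$, then $x$ has no neighbour over $u$. If $u$ is adjacent to $h(x)$, then $x$ has exactly two neighbours over $u$. They are of the form $y$ and $y\eta$, where $\langle x,y\rangle$ has argument $-\pi/10$ and $\langle x,y\eta\rangle$ has argument $\pi/10$.
\end{lemm}

\begin{proof}
Let $y$ lie over $u$. In the first case $\cos\theta<0$, so $|\langle x,y\rangle|^2<1/2<\cos^2(\pi/5)$. In the second case $\cos\theta=1/\sqrt5$, and
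$$|\langle x,y\rangle|^2\cos^2\frac{\pi}{10}=\frac{5+\sqrt5}{10}\cdot\frac{5+\sqrt5}8=\frac{3+\sqrt5}8=\cos^2\frac\pi5 .$$
As $y$ runs through the fibre, the argument of $\langle x,y\rangle$ takes ten equally spaced values. By (2), none of them lies strictly between $-\pi/10$ and $\pi/10$. So they are the odd multiples of $\pi/10$, and equality holds in (2) for the values $\pm\pi/10$ only.
\end{proof}

\ni We note two consequences. Let $u$ be adjacent to $h(x)$. Then

\vskip1mm
(a) $x$ has exactly one neighbour in each of the two half-fibres over $u$;

(b) $x$ and $x\eta$ have exactly one common neighbour over $u$.

\no{3.2} Denote the vertices of $\cI$ by $o_+$, $o_-$, $u_j$, $v_j$, with $j\in\bZ/5\bZ$. Here $o_+$ and $o_-$ are opposite vertices, the {\it poles}; the $u_j$ are the neighbours of $o_+$ and the $v_j$ those of $o_-$, in cyclic order; and $v_j$ is adjacent to $u_j$ and $u_{j+1}$. Let $\cI^0$ be the connected subgraph spanned by the ten vertices other than the poles.

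\begin{lemm}
Let $U\subset V$ consist of one half-fibre over each vertex of $\cI$. Then the part of $U$ lying over $\cI^0$ is connected.
\end{lemm}

\begin{proof}
By 3.1(a), $U$ is a regular covering of the edge graph of $\cI$, with group $Z$. As $Z$ has prime order, it is enough to find a triangle of $\cI^0$ which does not lift to a closed path.

For adjacent $x,y\in U$, write the argument of $\langle x,y\rangle$ as $\kappa(x,y)\pi/10$, with $\kappa(x,y)=\pm1$. The function $\kappa$ is antisymmetric and $Z$-invariant, so it descends to the oriented edges of $\cI$. Orient the surface of the icosahedron, and let $\kappa(\Delta)\in\{\pm1,\pm3\}$ be the sum of $\kappa$ along the boundary of a face $\Delta$. Then
\begin{equation}
\sum_\Delta\kappa(\Delta)=0.
\end{equation}
If $x,y,z$ lie over the vertices of $\Delta$, taken in positive order, the nonzero number $\langle x,y\rangle\langle y,z\rangle\langle z,x\rangle$ does not depend on their choice in the fibres. As the rotations permute the faces transitively, it does not depend on $\Delta$ either. Let $\beta$ be its argument. The boundary of $\Delta$ lifts to a path $x,y,z,x\zeta_\Delta$ in $U$, with $\zeta_\Delta\in Z$, and hence
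\begin{equation}
e^{i\pi\kappa(\Delta)/10}=e^{i\beta}\zeta_\Delta .
\end{equation}
Therefore the $\kappa(\Delta)$ are all congruent modulo $4$. Reversing the orientation if necessary, we may assume that each is $1$ or $-3$. By (4), exactly five of the twenty faces have the value $-3$. No two of these share an edge, so at most two of them contain a given pole. Thus both values occur among the ten faces which contain no pole. Now (5) shows that $\zeta_\Delta\neq1$ for one of these ten faces.
\end{proof}

\no{3.3} Denote the four elements of $\bF_2^2$ by $\sA,\sB,\sC,\sD$, and label the vertices of $\cI$ as follows.
$$\begin{array}{c|c|ccccc|ccccc|c}
u&o_+&u_0&u_1&u_2&u_3&u_4&v_0&v_1&v_2&v_3&v_4&o_-\\ \hline
p(u)&\sD&\sA&\sB&\sA&\sB&\sC&\sC&\sD&\sC&\sA&\sD&\sB
\end{array}$$
Adjacent vertices have different labels. For each pair of labels, the six vertices carrying them form a path:
$$\begin{array}{llll}
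\sA,\sB:&u_0,u_1,u_2,u_3,v_3,o_-\qquad&\sC,\sD:&o_+,u_4,v_4,v_0,v_1,v_2\\
\sA,\sC:&v_0,u_0,u_4,v_3,v_2,u_2&\sB,\sD:&u_3,o_+,u_1,v_1,o_-,v_4\\
\sA,\sD:&v_1,u_2,o_+,u_0,v_4,v_3&\sB,\sC:&u_4,u_3,v_2,o_-,v_0,u_1.
\end{array}$$

\heading{4. An even manifold and an odd manifold}

\no{4.1} Fix $x_0$ over $o_+$. Choose a function $\sigma:V\to\bF_2$ such that $\sigma(x\eta)=\sigma(x)+1$ for all $x$, and such that $\sigma$ vanishes on the five common neighbours of $x_0$ and $x_0\eta$. This is possible since, by 3.1(b), these five facets lie in different fibres. Translating by powers of $\eta$, we see that
\begin{equation}
\mbox{$\sigma$ is constant on the common neighbours of $x$ and $x\eta$, if $h(x)=o_+$.}
\end{equation}

Let $\Lambda=\bF_2\oplus\bF_2^2\oplus\bF_2$, let $\varepsilon$ be the first coordinate, and put
$$\lambda(x)=\big(1,\,p(h(x)),\,\sigma(x)\big),\qquad \delta=(0,0,1),\qquad\delta'=(0,\sA+\sB,1).$$
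Let $\Lambda'=\Lambda\oplus\bF_2e$, with $\varepsilon(e)=1$, and define $\lambda':V\to\Lambda'$ by
$$\lambda'(x)=e+\sigma(x)\delta'\ \ \mbox{if }h(x)=o_+,\qquad\lambda'(x)=\lambda(x)\ \ \mbox{otherwise}.$$
Both maps are constant on half-fibres.

\begin{lemm}
The maps $\lambda$ and $\lambda'$ are colourings. For every $t\in V$, the values of $\lambda$ on the neighbours of $t$ span $\Lambda$.
\end{lemm}

\begin{proof}
By Lemma 3, the span of the values of $\lambda$ on the neighbours of $t$ contains $\delta$, and contains $(1,p(u),0)$ for the three vertices $u$ of any face at $h(t)$. These four vectors form a basis of $\Lambda$. It follows also that the image of $\lambda'$ spans $\Lambda'$.

Let $K$ be a set of pairwise adjacent facets. Then $h(K)$ is contained in a face of $\cI$, so the vectors $(1,p(u))$, $u\in h(K)$, are linearly independent. A fibre contains at most two elements of $K$, and their colours under $\lambda$ differ by $\delta$. By 3.1(b), at most one fibre contains two. Hence $\lambda$ takes independent values on $K$.

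The same follows at once for $\lambda'$, unless $K$ contains two facets over $o_+$. In that case we must check that $\delta'$ is not in the span of the colours of the remaining elements of $K$, of which there are at most two. By (6), a vector of this span with first coordinate $0$ has last coordinate $0$. So it is not $\delta'$.
\end{proof}

\no{4.2} Let $M=M(\lambda)$ and $M'=M(\lambda')$. They consist of $16$ and $32$ copies of $P$ respectively, so $\chi(M)=136$ and $\chi(M')=272$.

Choose a half-fibre $T_+$ over $o_+$, a half-fibre $T_-$ over $o_-$, and an element $t_0$ of $T_-$. The ten facets in $T=T_+\cup T_-$ are pairwise non-adjacent. Put
$$Y=Y(\lambda,T),\qquad Y'=Y(\lambda',\{t_0\}).$$
By Lemma 5, these manifolds are connected, and $Y$ has a single boundary component $N_t$ over each $t\in T$. Since $\lambda'=\lambda$ on $t_0$ and on its neighbours, $Y'$ has two boundary components, corresponding to the cosets $\Lambda$ and $e+\Lambda$. The first of them, with its involution, is a copy of $(N_{t_0},\tau_{t_0})$.

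\begin{prop}
$b_1(Y)=b_1(Y')=0$.
\end{prop}

\begin{proof}
We verify the hypothesis of Lemma 1 for the two manifolds together. Let $\omega$ be a nonzero linear form on $\Lambda$ or $\Lambda'$, as the case may be.

(i) Suppose that $\omega(\delta)=1$. The set on which $\omega\circ\lambda=1$ consists of one half-fibre over each vertex, and it agrees with $U_\omega$ over $\cI^0$. So the part of $U_\omega$ over $\cI^0$ is connected, by Lemma 4. Every facet over a pole has a neighbour in this part, by 3.1(a). Hence $U_\omega$ is connected.

(ii) Suppose that $\omega(\delta)=0$, but that $\omega$ does not vanish on $\Lambda$. Let $J$ be the set of vertices $u$ with $\omega(1,p(u),0)=1$. It is either the set of all vertices or one of the six paths in 3.3. Over $\cI^0$, the set $U_\omega$ is the full inverse image of $J$. The fibres are connected and the poles are not adjacent, so 3.1(a) shows that $U_\omega$ is connected provided that $h(U_\omega)$ is.

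For $Y$ we have $h(U_\omega)=J$, which is connected. For $Y'$, the set $h(U_\omega)$ is $J\cup\{o_+\}$ or $J\setminus\{o_+\}$. The former is connected because $J$ contains some $u_j$. The latter case can occur only if $\omega(\delta')=0$. Then $J$ is the set of all vertices, or the path labelled $\sA,\sB$, or the path labelled $\sC,\sD$. Each of these remains connected when $o_+$ is deleted.

(iii) Suppose finally that $\omega$ vanishes on $\Lambda$. This concerns only $Y'$, and $U_\omega$ is then the fibre over $o_+$, which is connected.
\end{proof}

\no{4.3} The manifold $M$ is spin, as is every orientable small cover of dimension four. Indeed, for $\xi_1,\xi_2\in H^1(M,\bF_2)$ we have
$$(\xi_1\xi_2)^2={\rm Sq}^1(\xi_1^2\xi_2)=w_1(M)\,\xi_1^2\xi_2=0 .$$
Such products span $H^2(M,\bF_2)$, by 2.2. So all squares of classes of degree two vanish, and $w_2(M)=0$ by Wu's formula and Poincar\'e duality. For the second colouring we have the following.

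\begin{prop}
There is a class $z\in H_2(Y',\bZ)$ with $\langle w_2(Y'),z\rangle\neq0$. Consequently, a closed oriented four-manifold which contains the interior of $Y'$ as an open subset has odd intersection form.
\end{prop}

\begin{proof}
Let $W'$ be generated by the $s_x$ with $x\neq t_0$, and let $\Gamma=\pi_1(Y')$ be the kernel of $W'\to\Lambda'$. Assume that there is no such $z$. Then the image of $w_2(Y')$ in
$$H^2(\Gamma,\bC^\times)={\rm Hom}(H_2(Y',\bZ),\bC^\times)$$
is trivial. By 2.3, this means that there is a homomorphism $\rho:\widetilde\Gamma\to\bC^\times$ with $\rho(-1)=-1$. Induce $\rho$ to $\widetilde{W'}$. The induced representation has a basis $(E_\alpha)_{\alpha\in\Lambda'}$ in which
$$n_xE_\alpha=f_x(\alpha)E_{\alpha+\lambda'(x)},\qquad f_x(\alpha)\in\bC^\times,$$
for all $x\neq t_0$. For adjacent facets $x,y$ other than $t_0$, relation (3) becomes
\begin{equation}
f_x(\alpha+\lambda'(y))\,f_y(\alpha)=-f_y(\alpha+\lambda'(x))\,f_x(\alpha).
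\end{equation}

For each half-fibre $a$ not lying over $o_-$, define an invertible operator $R_a$ by
$$R_aE_\alpha=\Big(\prod_{x\in a}f_x(\alpha)\Big)E_{\alpha+\lambda'(a)} .$$
Suppose that some $x\in a$ is adjacent to some $y\in b$. Then $x\zeta$ is adjacent to $y\zeta$ for each of the five elements $\zeta$ of $Z$. Multiplying the five corresponding instances of (7), we get
\begin{equation}
R_aR_b=(-1)^5R_bR_a=-R_bR_a .
\end{equation}
By 3.1, this applies to any two distinct half-fibres which lie over the same vertex or over adjacent vertices.

Let $a,a'$ be the half-fibres over $u_3$, let $b,b'$ be those over $u_4$, and let $c,c'$ be those over $o_+$. As $p(u_3)+p(v_3)=\sA+\sB$, one of the half-fibres over $v_3$, say $d$, satisfies $\lambda'(a)+\lambda'(d)=\delta'$. Moreover,
$$\lambda'(a)+\lambda'(a')=\lambda'(b)+\lambda'(b')=\delta,\qquad\lambda'(c)+\lambda'(c')=\delta' .$$
It follows that the two operators
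$$\Phi=R_aR_{a'}R_bR_{b'},\qquad\Psi=R_aR_cR_{c'}R_d$$
are diagonal in the basis $(E_\alpha)$. In particular, they commute.

On the other hand, $o_+$ and $v_3$ are both adjacent to $u_3$ and to $u_4$. So by (8), each of $R_c$, $R_{c'}$, $R_d$ anticommutes with all four factors of $\Phi$, and hence commutes with $\Phi$. The operator $R_a$ commutes with the first factor of $\Phi$ and anticommutes with the other three. Therefore $\Phi\Psi=-\Psi\Phi$. As these operators are invertible, this is a contradiction. The last assertion follows from Wu's formula.
\end{proof}

Proposition 1 and Lemma 2 give $b_1(M)=b_1(M')=0$. In view of (1), we have established the following.

\begin{theo}
The closed oriented hyperbolic four-manifolds $M$ and $M'$ have first Betti number zero. The manifold $M$ is spin, with intersection form $\even_{67,67}$. The intersection form of $M'$ is $\odd_{135,135}$.
\end{theo}

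\ni{\bf Remark.} The arXiv version of [MZ] contains a remark to the effect that the intersection form is even for all four-manifolds obtained from colourings. The manifold $M'$ shows that this fails when $\dim\Lambda=5$. The results of [MZ] on small covers are not affected.

\heading{5. Gluing along graphs and the main result}

\no{5.1} Let $k\geqslant1$ and $0\leqslant g\leqslant4(k-1)$ be integers. We form a graph $G$ with vertices $1,\ldots,k$ by joining $j$ to $j+1$, for each $j<k$, with at least one and at most five edges, using $k-1+g$ edges in all. Then $G$ is connected and $b_1(G)=g$. Label the edges between $j$ and $j+1$ with distinct elements of $T_+$ if $j$ is odd, and with distinct elements of $T_-$ if $j$ is even. The edges at any vertex then have distinct labels, and no edge at the vertex $1$ has its label in $T_-$.

Take a copy $Y_j$ of $Y$ for each vertex $j$. For an edge with label $t$ joining $j$ to $j+1$, glue the component $N_t$ of $\partial Y_j$ to the component $N_t$ of $\partial Y_{j+1}$ by $\tau_t$. Identify every remaining boundary component $N_t$ with itself by $\tau_t$. The resulting manifold $M_{k,g}$ is a connected $k$-fold covering of $M$. So it is hyperbolic and spin, and $\chi(M_{k,g})=136k$. By Proposition 1 and Lemma 2, its first Betti number is $g$.

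\no{5.2} Now we change one step of this construction. Instead of identifying the component $N_{t_0}$ of $\partial Y_1$ with itself, we glue it by $\tau_{t_0}$ to the first boundary component of $Y'$ (see 4.2). We identify the second boundary component of $Y'$ with itself, as in $M'$. This gives a closed connected hyperbolic manifold $M'_{k,g}$, with $\chi(M'_{k,g})=136(k+2)$. Its first Betti number is again $g$, by Proposition 1 and Lemma 2.

Every gluing joins two copies of $P$ of opposite signs by the identity of a facet. So $M'_{k,g}$ is oriented, and its fundamental group, like that of $M_{k,g}$, is a subgroup of finite index of the arithmetic group $W$. By Proposition 2, its intersection form is odd. Using (1) we obtain the following table.
$$\begin{array}{ccccc}
&\chi&b_1&\mbox{form}&r\\
M_{k,g}&136k&g&\even_{r,r}&68k-1+g\\
M'_{k,g}&\ \ 136(k+2)\ \ &g&\odd_{r,r}&\ \ 68k+135+g
\end{array}$$

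For $k\geqslant18$ we have $4(k-1)\geqslant68$, so $g$ can take each of the values $0,1,\ldots,67$. Hence the first row contains every $r\geqslant68\cdot18-1=1223$, and the second contains every $r\geqslant68\cdot18+135=1359$. This proves our main result.

\begin{theo}
For every $r\geqslant1223$, the form $\even_{r,r}$ is the intersection form of a closed arithmetic hyperbolic spin four-manifold. For every $r\geqslant1359$, the form $\odd_{r,r}$ is the intersection form of a closed oriented arithmetic hyperbolic four-manifold.

In particular, a unimodular symmetric bilinear form of rank at least $2718$ is the intersection form of a closed oriented hyperbolic four-manifold if, and only if, its signature is zero.
\end{theo}

\heading{6. Prescribing the first Betti number}

For a given first Betti number, the manifolds of \S5 realize only one residue class of $r$ modulo $68$. We shall now obtain the other classes, when the first Betti number is large enough.

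\no{6.1} We will use the following known results.

\vskip1mm
(a) The Coxeter simplex group $[5,3,3,5]$ has a torsion-free normal subgroup of finite index whose quotient $\mathscr D$, the Davis manifold, is a closed orientable hyperbolic four-manifold with $\chi(\mathscr D)=26$ ([D]). It is spin ([RT]).

(b) After a conjugation, $[5,3,3,5]$ is commensurable with $[4,3,3,5]$ ([JKRT]), and hence with $W$.

(c) Every convex cocompact subgroup of $W$ is an intersection of subgroups of finite index ([H]). This property passes to any lattice $\Gamma$ commensurable with $W$. By Scott's criterion ([Sc], Lemma 1.4), if $\Gamma$ is torsion-free and $\Gamma_0\subset\Gamma$ is convex cocompact, then any compact subset of $\bH^4/\Gamma_0$ embeds in some intermediate finite covering of $\bH^4/\Gamma$.

\vskip1mm
By (a), a reflection in $[5,3,3,5]$ induces an isometric involution of $\mathscr D$. Its fixed point set has a component $S_{\mathscr D}$ which is a closed embedded totally geodesic hypersurface.

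\begin{lemm}
Let $\Gamma$ be a torsion-free lattice commensurable with $W$. For $1\leqslant j\leqslant m$, let $Q_j$ be a subgroup of $\Gamma$ acting cocompactly on a hyperplane $\Pi_j$; repetitions are allowed. Then the immersions $\Pi_j/Q_j\to\bH^4/\Gamma$ lift to embeddings in a connected finite covering, whose images are disjoint and have connected complement.
\end{lemm}

\begin{proof}
This is a standard application of Klein's combination theorem. Recall that the pairs of fixed points of the hyperbolic elements of $\Gamma$ are dense in the set of pairs of points at infinity.

A Dirichlet domain for $Q_j$ centred on $\Pi_j$ is the inverse image of a compact polyhedron under the orthogonal projection to $\Pi_j$. So it contains half-spaces on both sides of $\Pi_j$. Let $\gamma_j$ be a high power of a hyperbolic element of $\Gamma$ with a fixed point inside the ideal boundary of each of two such half-spaces, one on either side. Then $\Gamma_j=\langle Q_j,\gamma_j\rangle$ has a finite-sided convex fundamental polyhedron $F_j$, obtained by removing two small half-spaces from the Dirichlet domain. The two new faces are paired by $\gamma_j$ and lie on opposite sides of $\Pi_j$. Hence $\Pi_j/Q_j$ embeds in $\bH^4/\Gamma_j$, and some loop crosses it exactly once. Let $C_j\subset F_j$ be the compact set lying over the union of this hypersurface and this loop.

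Choose half-spaces $B_1,\ldots,B_m$ with disjoint closures in $\bH^4\cup\partial\bH^4$. The ideal boundary of $F_j$ has nonempty interior. Take a hyperbolic element of $\Gamma$ with repelling point in this interior and attracting point inside the ideal boundary of $B_j$. Conjugating $\Gamma_j$ by a high power of it, we may assume that $C_j$ and the complement of $F_j$ lie in the interior of $B_j$. Then the $\Gamma_j$ generate their free product $\Gamma_0$, with fundamental polyhedron $\bigcap F_j$. As $\Gamma_0$ has no parabolic elements, it is convex cocompact. In $\bH^4/\Gamma_0$ the $m$ hypersurfaces are embedded and disjoint, and each is crossed exactly once by a loop which misses the others. By 6.1(c), the same holds in a finite covering of $\bH^4/\Gamma$. The loops show that the complement of the hypersurfaces is connected.
\end{proof}

\no{6.2} Let $S_1\subset X_1$ and $S_2\subset X_2$ be closed connected embedded totally geodesic hypersurfaces, one-sided or two-sided, in closed connected oriented hyperbolic four-manifolds. Let $\varphi$ be an orientation-preserving isometry between tubular neighbourhoods which carries $S_1$ to $S_2$. Cut $X_j$ along $S_j$; the boundary so created is the unit normal bundle of $S_j$. Glue each unit normal vector $\nu$ of $S_1$ to $-d\varphi(\nu)$. We shall call the result the {\it sum} of $X_1$ and $X_2$ along these hypersurfaces.

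The sum is a closed oriented hyperbolic manifold of Euler characteristic $\chi(X_1)+\chi(X_2)$, and it is connected if $X_1\setminus S_1$ is. A neighbourhood of the seam is a double covering of the common tubular neighbourhood. Hence if $X_1$ and $X_2$ have spin structures which correspond under $\varphi$, the sum has a spin structure extending them.

\no{6.3} Fix spin structures on $M$ and $\mathscr D$, that is, lifts of their fundamental groups to ${\rm Spin}(4,1)$. By 6.1(b) we may assume that these two groups are commensurable. The two lifts agree on a subgroup of index at most two of their intersection. Let $Q$ be the stabilizer in this subgroup of a hyperplane $\Pi$ containing a facet of $P$; it acts cocompactly on $\Pi$. Choose $t_1\in T_-$ different from $t_0$, and let $S=N_{t_1}/\tau_{t_1}$, a one-sided hypersurface of $M$.

Lemma 6 gives a finite covering of $M$ containing lifts of $\Pi/Q$ and of $S$, and a finite covering of $\mathscr D$ containing a lift of $\Pi/Q$ and $67$ lifts of $S_{\mathscr D}$. In both coverings the lifts are embedded and disjoint, with connected complement. Let $L_0$ be the sum of these two coverings along $\Pi/Q$. For $1\leqslant j\leqslant67$, let $L_j$ be the sum of $L_{j-1}$ and $\mathscr D$ along the $j$th lift of $S_{\mathscr D}$. Each $L_j$ is a closed connected hyperbolic spin manifold, with
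$$\chi(L_j)=\chi(L_0)+26j ,$$
and it contains a copy of a neighbourhood of $S$, with the spin structure coming from $M$. Note that $\chi(L_0)$ is even, by (1).

Cutting $L_j$ along $S$ gives a manifold $L_j^{\circ}$ with connected boundary $N_{t_1}$. Let $\beta_j$ be the dimension of the cokernel of $H_1(N_{t_1},\bQ)\to H_1(L_j^\circ,\bQ)$.

\no{6.4} In both $M_{k,g}$ and $M'_{k,g}$, the component $N_{t_1}$ of $\partial Y_1$ has been identified with itself, and so provides a copy of $S$. Let $X$ be the sum of $L_j$ with one of these two manifolds along $S$. In the first case $X$ is spin, and we put $m=0$. In the second case its intersection form is odd, by Proposition 2, and we put $m=2$.

The manifold obtained by cutting $M_{k,g}$ or $M'_{k,g}$ along $S$ has first Betti number $g$, by Lemma 2. The group $H_1(N_{t_1},\bQ)$ maps to zero in its homology, since $b_1(Y_1)=0$. So the Mayer--Vietoris sequence and (1) give
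\begin{equation}
b_1(X)=g+\beta_j,\qquad r=\tfrac12\chi(L_0)+13j+68(k+m)-1+b_1(X).
\end{equation}

Let $c$ be the largest of the numbers $\beta_0,\ldots,\beta_{67}$ and $\frac12\chi(L_0)+1075$. Suppose that $b\geqslant c$ and $r\geqslant18b+c$, and let $m$ be $0$ or $2$. Since $13$ is prime to $68$, there are integers $j$ and $k$, with $0\leqslant j\leqslant67$, such that
$$r=\tfrac12\chi(L_0)+13j+68(k+m)-1+b.$$
As $13\cdot67+68\cdot3=1075$, we have $68(k-1)\geqslant r-b-c\geqslant17b$. Hence $k\geqslant1$, and $g=b-\beta_j$ satisfies $0\leqslant g\leqslant4(k-1)$. For these values of $j$, $k$ and $g$, formulae (9) yield the following.

\begin{theo}
There is a constant $c$ such that, for all integers $b\geqslant c$ and $r\geqslant18b+c$, each of $\even_{r,r}$ and $\odd_{r,r}$ is the intersection form of a closed oriented hyperbolic four-manifold with first Betti number $b$. For $\even_{r,r}$ the manifold can be chosen to be spin.
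\end{theo}

\vskip5mm
\centerline{\bf References}
\vskip3mm

{\parindent=0pt\parskip=1.5mm

[Ch] Chern, S.-S., {\it On curvature and characteristic classes of a Riemann manifold.} Abh.\,Math.\,Sem.\,Univ.\,Hamburg {\bf 20}(1955), 117--126.

[CP] Choi, S., Park, H., {\it On the cohomology and their torsions of real toric objects.} Forum Math.\,{\bf 29}(2017), 543--553.

[Co] Coxeter, H.\,S.\,M., {\it Regular complex polytopes,} second edition. Cambridge U.\,Press, Cambridge (1991).

[D] Davis, M.\,W., {\it A hyperbolic $4$-manifold.} Proc.\,A.M.S.\,{\bf 93}(1985), 325--328.

[DJ] Davis, M.\,W., Januszkiewicz, T., {\it Convex polytopes, Coxeter orbifolds and torus actions.} Duke Math.\,J.\,{\bf 62}(1991), 417--451.

[GP] Gromov, M., Piatetski-Shapiro, I., {\it Non-arithmetic groups in Lobachevsky spaces.} Publ.\,Math.\,IHES No.\,{\bf 66}(1988), 93--103.

[H] Haglund, F., {\it Finite index subgroups of graph products.} Geom.\,Dedicata {\bf 135}(2008), 167--209.

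[JKRT] Johnson, N.\,W., Kellerhals, R., Ratcliffe, J.\,G., Tschantz, S.\,T., {\it Commensurability classes of hyperbolic Coxeter groups.} Linear Algebra Appl.\,{\bf 345}(2002), 119--147.

[L] Lubotzky, A., {\it Free quotients and the first Betti number of some hyperbolic manifolds.} Transform.\,Groups {\bf 1}(1996), 71--82.

[MZ] Ma, J., Zheng, F., {\it Orientable hyperbolic $4$-manifolds over the $120$-cell.} Math.\,Comp.\,{\bf 90}(2021); arXiv:1801.08814.

[M] Martelli, B., {\it Hyperbolic four-manifolds.} arXiv:1512.03661.

[MRS1] Martelli, B., Riolo, S., Slavich, L., {\it Compact hyperbolic manifolds without spin structures.} Geom.\,Topol.\,{\bf 24}(2020); arXiv:1904.12720.

[MRS2] Martelli, B., Riolo, S., Slavich, L., {\it Convex plumbings in closed hyperbolic $4$-manifolds.} Geom.\,Dedicata {\bf 212}(2021), 243--259.

[RT] Ratcliffe, J.\,G., Tschantz, S.\,T., {\it On the Davis hyperbolic $4$-manifold.} Topology Appl.\,{\bf 111}(2001), 327--342.

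[Sc] Scott, P., {\it Subgroups of surface groups are almost geometric.} J.\,London Math.\,Soc.\,(2) {\bf 17}(1978), 555--565.

[Se] Serre, J-P., {\it A course in arithmetic.} Springer-Verlag, New York (1973).

[V] Vesnin, A.\,Yu., {\it Three-dimensional hyperbolic manifolds of L\"obell type.} Siberian Math.\,J.\,{\bf 28}(1987), 731--734.

}

\end{document}
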